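\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\nul}{\mathfrak n}
\newcommand{\vv}{\mathfrak v}
\newcommand{\ee}{\mathfrak e}
\newcommand{\pp}{\mathsf p}
\newcommand{\VV}{\mathsf V}
\newcommand{\PP}{\mathsf P}
\newcommand{\tP}{\widetilde P}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Op}{Op}
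\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Einstein vacuum equations in $H^s$, $s>5/3$]{The time of existence for the Einstein vacuum equations with data in $H^s$, $s>5/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the time of existence of a smooth solution of the Einstein vacuum equations in $3+1$ dimensions is bounded below in terms of the $H^s\times H^{s-1}$ size of its data, for every $s>5/3$. The data need not be small or maximal. The exponent lies one third of a derivative below that of the bounded $L^2$ curvature theorem, and one sixth above scaling. The proof combines a trilinear estimate, which exploits a second order null structure, with a Strichartz estimate obtained from almost conserved direction operators. No exact solution of the eikonal equation is used.
\end{abstract}
\maketitle

\section{Introduction}

An initial data set for the Einstein vacuum equations ${\bf Ric}({\bf g})=0$ on $\R^3$ is a Riemannian metric $g$ together with a symmetric tensor $k$ such that
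\begin{equation}\label{constr}
\nabla^jk_{ij}=\nabla_i\tr k,\qquad R(g)=|k|^2-(\tr k)^2 .
\end{equation}
We call it \emph{smooth} if $g$ tends to the Euclidean metric at infinity and $\pr g,k\in H^m$ for all $m$. Here and below $\pr$ is the spatial coordinate gradient. The only result on the Cauchy problem that we shall use is the classical one.

\begin{theorem}[\cite{CB,HKM}]\label{classical}
A smooth data set has a smooth vacuum development in wave coordinates on a slab $[-T,T]\times\R^3$, with unit lapse and zero shift at $t=0$, and with the derivatives of ${\bf g}$ in every $H^m$.
\end{theorem}

The energy method bounds $T$ from below in terms of $\|(\pr g,k)\|_{H^{s-1}}$ when $s>5/2$. The scaling exponent is $3/2$. Strichartz estimates for rough metrics, due to Bahouri--Chemin \cite{BC} and Tataru \cite{Ta}, brought the requirement down to $s>13/6$. Klainerman and Rodnianski \cite{KR} reached $s>2$; see Smith--Tataru \cite{ST} for general quasilinear equations and Wang \cite{W} for an elliptic gauge. The endpoint $s=2$, for maximal foliations, is the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}. Below $s=2$ one loses control of the radius of injectivity of null hypersurfaces, and for this reason it was suggested in \cite{KRS} that their exponent is optimal. We show that, for the time of existence, it is not.

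\begin{main}
Let $5/3<s\le3$ and let $(g,k)$ be a smooth data set with
\[
c_0\le (g_{ij})\le c_0^{-1},\qquad \|(\pr g,k)\|_{B^{s-1}_{2,\infty}}\le M .
\]
There exist $T,C>0$, depending only on $s,c_0,M$, and a smooth vacuum metric
\begin{equation}\label{metric}
{\bf g}=-N^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)
\end{equation}
on $[0,T]\times\R^3$, inducing the given data at $t=0$, such that
\[
\tfrac12\le N\le2,\quad |\beta|\le1,\quad \tfrac12c_0\le (g_{ij})\le 2c_0^{-1},\quad \|(\pr g,k)(t)\|_{B^{s-1}_{2,\infty}}\le C .
\]
In particular, for every $s>5/3$, the time of existence is bounded below in terms of $c_0$ and $\|(\pr g,k)\|_{H^{s-1}}$.
\end{main}

\begin{remark}
The slab is globally hyperbolic, and the normal curves of its foliation have length at least $T/2$. So the theorem bounds the size of the maximal development from below. As in \cite{KRS}, the coordinates are not wave coordinates, and we claim nothing about those. In wave coordinates even $H^2$ regularity may fail to propagate \cite{EL}.
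\end{remark}

\begin{remark}
As in \cite{KR,KRS}, the theorem concerns smooth solutions; uniqueness and continuous dependence for rough data are not discussed. The natural goal is $s>3/2$, and we do not reach it. The missing $1/6$ is lost in Theorem \ref{Str}. It is the loss that Tataru \cite{Ta} found for metrics with $\pr{\bf g}\in L^1L^\infty$, and which is sharp in that class \cite{ST0}. Our metrics are essentially only in $L^2C^{1/2}$.
\end{remark}

In a suitable elliptic gauge the metric is, up to quadratic terms, a transverse traceless wave. The interaction of three such waves vanishes to second order when they are parallel, which is also the order of vanishing of the resonance function. One can therefore hope to remove the quadratic terms by normal forms \cite{Sh}, and to replace the control norm $\|\pr{\bf g}\|_{L^1L^\infty}$ by the square of $\|{\bf g}\|_{L^2C^{1/2}}$. Ai, Ifrim and Tataru \cite{AIT} proved such a balanced estimate for timelike minimal surfaces and came within $1/4$ derivative of scaling. Moschidis and Rodnianski \cite{MR} came within $1/6$ for that equation by a choice of gauge. The curvature of a minimal surface is quadratic in the unknown. Ours is linear, and our normal forms are singular at small angles.

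Two devices deal with this. First, an interaction at frequency $\nu$ and angle $\theta$ is examined on time intervals of length $(\theta^2\nu)^{-1}$. On these intervals the angular projection of the lowest frequency is bent along approximate null hypersurfaces. Second, although the direction of a wave changes by $\|{\bf g}\|_{L^2C^{1/2}}$, a corrected direction changes only by the square of that norm. Spectral projections of the corrected direction then take the place of wave packets.

We borrow several other tools. Spaces of bounded quadratic variation come from \cite{KoT,HHK}, and the subdivision of time from \cite{BC,Ta}. The counting of tubes comes from \cite{ST}, and induction on scales from \cite{Wo,KRT}. The form of Theorem \ref{Str} is that of the improved Strichartz estimates of \cite{KT}. The recursion in Lemma \ref{dress} is modelled on Tao's renormalization \cite{Tao}. Our gauge is a variant of the one in \cite{AM,W}.

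Section \ref{s2} reduces the Main Theorem to two estimates, and Section \ref{s3} derives it from them. They are proved in Sections \ref{s4} and \ref{s5}. The reduction steps are justified in Section \ref{s6}.

\section{Reduction to trilinear and Strichartz estimates}\label{s2}

Frequencies $\la,\mu,\nu\ge1$ are dyadic, and $F_\nu=P_\nu F$ is the Littlewood--Paley decomposition in $x$, with $P_1$ containing all low frequencies. Fix a small $\kappa=\kappa(c_0)$. We put $F_{<\nu}=P_{\le\kappa\nu}F$ and call $\nu$ \emph{large} if $\nu\ge\kappa^{-2}$. By $\tP_\la$ we denote any multiplier $q(D/\la)$ with $q\in C_c^\infty(\R^3\setminus0)$.

We write $\hat\xi=\xi/|\xi|$, and $\|\cdot\|$ for the $L^2(\R^3)$ norm or the operator norm on $L^2$. The left quantization of a linear or bilinear symbol is $\Op$, and $\#$ is the composition of symbols. We separate variables in smooth symbols by Fourier series, usually without comment. Finally,
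\[
\langle F\rangle_\nu=\sup_x\Big(\nu^3\int_{|y-x|\le1/\nu}|F|^2dy\Big)^{1/2}.
\]
This is comparable to $\|F\|_\infty$ if $F$ has frequency $\les\nu$. By Cauchy--Schwarz,
\begin{equation}\label{mor}
\|\tP_\nu(FF')\|_\infty\les\langle F\rangle_\nu\langle F'\rangle_\nu,\qquad
\|\tP_\nu(FF')\|+\|F\,\tP_\nu F'\|\les\langle F\rangle_\nu\|F'\|.
\end{equation}The reduction consists of the following steps.

\begin{itemize}
\item \emph{The gauge.} Let $\Gamma^i=g^{ab}\Gamma^i_{ab}$ and
\[
G=(\tr k,-\Gamma),\quad n=(N-1,\beta),\quad \gamma=(g,n),\quad \Theta=(\pr\gamma,k).
\]
We determine the lapse and shift by
\begin{equation}\label{gauge}
\pr_tG+n=\pr_tG^0,\qquad G^0(t)=P_1G(0)+\sum_{\nu\ge2}e^{-t\nu}P_\nu G(0).
\end{equation}
This is an elliptic system for $n$, and it puts no restriction on the data. The letter $c$ stands for any smooth function of $\gamma$, and $c_{<\nu}$ means $P_{\le\kappa\nu}[c(\gamma)]$. The same notation is used for symbols.

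\item \emph{Rescaling.} It suffices to fix $s=\frac53+4\vs<\frac74$ and to propagate every regularity $\sigma\in[s,3]$. Set
\[
\|F\|_{(\rho)}=\|F_1\|_{L^4}+\|\pr F_1\|+\sup_{\nu\ge2}\nu^\rho\|F_\nu\|,
\]
\[
e_\sigma=\|(\pr g,k)(0)\|_{(\sigma-1)},\qquad E_\sigma=\sup_{[0,T]}\|\Theta\|_{(\sigma-1)} .
\]
Since $s<7/4$, Bernstein's inequality shows that the data $(g(\varrho x),\varrho k(\varrho x))$ have $e_s\les\varrho^{s-3/2}M$ for $\varrho\le1$. We may thus assume $e_s\le\ep^2$, with $\ep$ as small as we wish, and we shall solve up to time $\ep$. Implicit constants never depend on $\ep$. From now on $T\le\ep$ and $E'_\sigma=e_\sigma+\ep E_\sigma$.

\item \emph{The control parameter.} Define
\[
B(t)=t^{-5/12}+\ep^{-1}\sup_{\nu\le\mu}\mu^{\vs}\nu^{-1/2}\langle\Theta_\mu(t)\rangle_\nu,\qquad a(I)=\int_IB^2dt .
\]

\item \emph{The half wave.} Let $p^\pm=\pm N|\xi|_g-\beta\cdot\xi$ and $p=p^+$. Let $\Pi(g,\xi)$ be the $g$-orthogonal projection onto the symmetric tensors that are traceless and transverse to $\xi$, which we call TT. With the paradifferential operators $T_q=\sum_{\nu\ge1/\kappa}\Op(q_{<\nu})P_\nu$ of Bony \cite{Bo}, put
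\[
u=T_\Pi\, g-2i\,T_{\Pi/|\xi|_g}k,\qquad \HH=\tfrac12(T_p+T_p^*),\qquad L=\pr_t+i\HH .
\]
Let $S(t,t')$ be the unitary propagator of $L$. We write $u^+=u$ and $u^-=\bar u$. Likewise $\HH^\pm,L^\pm,S^\pm$ are these operators and their complex conjugates. Taking the supremum over partitions of $I$, define
\[
|w|_I^2=\sup\sum_j\|w(t_{j+1})-S(t_{j+1},t_j)w(t_j)\|^2,
\]
\[
\|w\|_{V(I)}=\sup_I\|w\|+|w|_I,\qquad X_\sigma=\sup_\la\la^\sigma\|u_\la\|_{V([0,T])}.
\]
For a function that carries the sign $-$ we use $S^-$ in place of $S$.

\item \emph{The bootstrap assumptions.} Let $Z_\la=\zeta(D/\la)(1,D/\la)$, where $\zeta\in C_c^\infty(\R^3\setminus0)$ is real and equals $1$ for $\frac14\le|\xi|\le4$. On $[0,T]$ we assume
\begin{gather}
\tfrac12c_0\le g\le2c_0^{-1},\qquad\|(\pr g,k)\|_{(s-1)}\le\ep,\tag{B1}\\
X_s\le\ep,\qquad a([0,T])\le1,\tag{B2}\\
\|[Z_\la,S(t,t')]\|\le a([t',t])^{1/2}\quad\text{for all $\la$ and all $t'<t$}.\tag{B3}
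\end{gather}
\end{itemize}

\begin{lemma}[Continuation]\label{cont}
There is a smooth solution in the gauge \eqref{gauge} for a short time. Under \textup{(B1)} we have $\|n\|_{B^\sigma_{2,\infty}}\les E'_\sigma$, and hence $E_s\les\ep$. A solution on $[0,T)$ that satisfies \textup{(B1)} and has $E_3<\infty$ extends smoothly beyond $T$.
\end{lemma}

\begin{definition}
Let $\nu\les\la$, and let $\iota_0,\iota_1,\iota_2$ be signs. For $|\eta|\sim\nu$ and $|\xi|\sim|\xi'|\sim\la$, where $\xi'=\xi+\eta$, put
\[
\vartheta^2=|\iota_0\hat\eta-\iota_1\hat\xi|^2+|\iota_0\hat\eta-\iota_2\hat\xi'|^2,\qquad
\Omega=p^{\iota_2}(\xi')-p^{\iota_1}(\xi)-p^{\iota_0}(\eta).
\]
A symbol supported in this region is \emph{null} if it has the form $\nul=N\nu\,\nul_0(g,\eta/\nu,\xi/\la)$, with $\nul_0$ bounded in $C^\infty$ and $\nul_0=O(\vartheta^2)$. The associated \emph{null form} is
\[
\NN(h,w,w')=\int\Op(\nul)(h,w)\,\overline{w'}\,dx .
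\]
A \emph{null potential} is an operator $\mathsf M_\nu w=\sum_\pm\tP_\la\Op(\nul^\pm)(u_\nu^\pm,w)$, where $\nul^\pm$ is null with $\iota_0=\pm$.
\end{definition}

The quotient $\Omega/N$ depends on $\gamma$ only through $g$. By the law of cosines $|\Omega|\sim\nu\vartheta^2$, with one exception: if $\iota_1\ne\iota_2$ and $\nu\ll\la$, then $\vartheta\sim1$ and $|\Omega|\sim\la$.

The next three results assume (B1)--(B3).

\begin{proposition}[Structure of the equations]\label{struct}
Let $\nu\le\mu$.

\textup{(a)} We have $|\gamma(x)-\gamma(y)|\les\ep B\,(|x-y|^{1/2+\vs}+|x-y|)$, and
\begin{gather*}
\langle\Theta\rangle_\nu+\|\pr c_{<\nu}\|_\infty+\nu\|c-c_{<\nu}\|_\infty+\|\pr_t[c(g)]_{<\nu}\|_\infty\les\ep\min(\nu,\nu^{1/2-\vs}B),\\
\langle u_\mu\rangle_\nu\les\ep\nu^{1/2}\mu^{-1-\vs}B,\qquad \|\pr_tu_\nu\|_\infty\les\nu^{1/2}B,\qquad\|Lu_\nu\|_\infty\les\ep\nu^{-\vs}B^2 .
\end{gather*}

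\textup{(b)} For large $\nu$, and with $b^\pm=(\frac12\Pi,\,0,\,\pm\frac{i|\xi|_g}{4\nu}\Pi)$, we have $(g_\nu,n_\nu,\nu^{-1}k_\nu)=\sum_\pm\Op(b^\pm_{<\nu})u^\pm_\nu+r_\nu$, where
\[
\|r_\nu\|_\infty\les\ep\nu^{-1-\vs}B^2,\qquad \|r_\nu\|_{L^\infty L^2}+\nu^{1/2}\|r_\nu\|_{L^2L^2}\les\nu^{-\sigma}E'_\sigma .
\]

\textup{(c)} Let $\pp(x,\xi)$ be the left symbol of $\HH$, and let $|\xi|\sim\la$ be large. Then $\pp=p+O(\la^{1/2}B)$. For large $\nu\les\kappa\la$, its dyadic pieces in $x$ are
\[
\pp_\nu(\cdot,\xi)=\sum_\pm\Op\big(\vv^\pm_{<\nu}(x,\cdot,\xi)\big)u^\pm_\nu+O(\ep\la\nu^{-1-\vs}B^2),
\]
where $(\nu/\la)\vv^\pm(\gamma,\eta,\xi)$ is null with signs $(\pm,+,+)$. The error bounds persist under $\la\pr_\xi$. The same formula holds for $p$, with $\vv^\pm=\frac12\pr_gp(\xi)\Pi(\eta)$.

\textup{(d)} For large $\la$,
\[
Lu_\la=\sum_{\nu\les\la}\ \sum_{\mu\sim\la,\pm}\mathsf M_\nu u^\pm_\mu+\sum_{\mu\gg\la}F^\mu+R,\qquad\|R\|_{L^1L^2}\les\la^{-\sigma}E'_\sigma .
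\]
Here $\mathsf M_\nu$ has $(\iota_1,\iota_2)=(\pm,+)$, and $\int F^\mu\bar f$ is a sum of $O(1)$ terms $(\mu/\la)^2\NN(\overline{\tP_\la f},u^{\iota_1}_\mu,u^{\iota_2}_{\mu'})$ with $\mu'\sim\mu$ and $\iota_0=-$.
\end{proposition}

\begin{theorem}[Trilinear Theorem]\label{Tri}
Let $h,w,w'$ have frequencies $\sim\nu,\la,\la$ and carry the signs $\iota_0,\iota_1,\iota_2$. Suppose $\|w\|,\|w'\|\le1$ on $I$, and let $\Phi_*=\min(\|h\|_\infty,\|h\|\langle w\rangle_\nu)$. Then, up to a power of $\log2\nu$,
\begin{multline*}
\Big|\int_I\NN(h,w,w')\,dt\Big|\les\nu^{1/2}\|h\|_{L^2_IL^\infty}\big(a(I)^{1/2}+|w|_I+|w'|_I\big)\\
+\|L^{\iota_0}h\|_{L^1_IL^\infty}+\nu^{1/2}\|\Phi_*\|_{L^2(I)} .
\end{multline*}
\end{theorem}

\begin{theorem}[Strichartz Theorem]\label{Str}
For $\nu\le\la$,
\[
\big\|\langle\tP_\la w\rangle_\nu\big\|_{L^2([0,T])}\les\nu^{1/2}\la^{2/3+\vs}\|w\|_{V([0,T])} .
\]
\end{theorem}

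\section{Proof of the Main Theorem}\label{s3}

We begin with a commutator lemma, which is also used in the next two sections.

\begin{lemma}\label{comm}
Let $\mathsf Z=(\mathsf Z^1,\dots,\mathsf Z^m)$ be commuting bounded self-adjoint operators, and let $q\in C_c^\infty(\R^m)$. For any bounded $A$,
\[
\sum_{\om\in\theta\mathbb Z^m}\Big\|\Big[A,q\Big(\frac{\mathsf Z-\om}\theta\Big)\Big]f\Big\|^2\les\theta^{-2}\|[A,\mathsf Z]\|^2\|f\|^2 .
\]
The same holds for $A=L$ if $\mathsf Z$ depends on $t$.
\end{lemma}

\begin{proof}
Take $\theta=1$. Duhamel's formula gives $\|[A,e^{iy\cdot\mathsf Z}]\|\les|y|\,\|[A,\mathsf Z]\|$. By Poisson summation,
\[
\sum_\om e^{iy\cdot\om}q(z-\om)=\sum_{j\in\mathbb Z^m}\hat q(y+2\pi j)\,e^{i(y+2\pi j)\cdot z}.
\]
Put $z=\mathsf Z$, commute with $A$, and use Parseval's identity in $y\in[0,2\pi]^m$.
\end{proof}

Every $\tP_\la$ is a sum of $O(1)$ smooth functions of operators $Z_\mu$ with $\mu\sim\la$. Therefore (B3) gives
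\begin{equation}\label{mult}
\|[\tP_\la,S(t,t')]\|\les a([t',t])^{1/2},\qquad|\tP_\la w|_I\les|w|_I+a(I)^{1/2}\sup_I\|w\| .
\end{equation}
Apply Theorem \ref{Tri} with $h=u^\pm_\nu$ and $w'=\tP_\la S(t,0)f$. By Proposition \ref{struct}(a),
\begin{equation}\label{pot}
\Big\|\int_IS(0,t)\,\mathsf M_\nu w\,dt\Big\|\les\ep\nu^{-\vs/2}a(I)^{1/2}\|w\|_{V(I)} .
\end{equation}

\medskip\noindent\emph{Improvement of \textup{(B3)}.}
The symbol of $[Z_\la,\HH]$ is
\[
\int e^{ix\cdot\eta}\big(Z_\la(\xi+\eta)-Z_\la(\xi)\big)\hat\pp(\eta,\xi)\,d\eta .
\]
By Proposition \ref{struct}(c), this operator equals $\sum_\nu\mathsf M_\nu+O(\ep B^2)$. Duhamel's formula and \eqref{pot} give (B3) with an extra factor $C\ep$.

\medskip\noindent\emph{The energy estimate.}
We use Proposition \ref{struct}(d). Since $a$ is additive, \eqref{pot} shows that the null potentials contribute $O(\ep\la^{-\sigma}X_\sigma)$ to $\|u_\la\|_V$.

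To treat $F^\mu$, let $\bar h=\tP_\la S(t,0)f$ with $\|f\|=1$. The commutator $[\HH,\tP_\la]$ has norm $O(\la^{1/2}B)$ on $L^\infty$. So Theorem \ref{Str} gives
\[
\la^{1/2}\|h\|_{L^2L^\infty}\les\la^{5/3+\vs},\qquad\|L^-h\|_{L^1_IL^\infty}\les\la^{5/3+\vs}a(I)^{1/2}.
\]
Let $w=\ep^{-1}\mu^su^{\iota_1}_\mu$ and $w'=X_\sigma^{-1}\mu'^\sigma u^{\iota_2}_{\mu'}$. Both have $V$ norm at most $1$, and $\Phi_*\les\la^{1/2}\mu^{s-1-\vs}B$. Theorem \ref{Tri} bounds $\|\int_IS(0,t)F^\mu dt\|$, up to a power of $\log\la$, by
\[
(\mu/\la)^2\,\ep X_\sigma\mu^{-s-\sigma}\big(\la^{5/3+\vs}+\la\mu^{s-1-\vs}\big)\big(a(I)^{1/2}+|w|_I+|w'|_I\big).
\]
The last factor is square summable over any partition. So $F^\mu$ contributes $O(\ep\la^{-\sigma}(\mu/\la)^{1-\sigma}X_\sigma)$, which is summable in $\mu$.

At bounded frequencies, $\pr_t(\pr g,k)$ is $O(E_s)$ in $L^2$, by \eqref{eqg} and \eqref{eqk} below. These frequencies contribute $O(E'_\sigma)$ to both $X_\sigma$ and $E_\sigma$. Using also Proposition \ref{struct}(b), we obtain
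\[
X_\sigma\les E'_\sigma+\ep X_\sigma,\qquad E_\sigma\les X_\sigma+E'_\sigma .
\]
Hence
\begin{equation}\label{energy}
X_\sigma+E_\sigma\les e_\sigma\qquad(s\le\sigma\le3).
\end{equation}
With $\sigma=s$ this improves the bounds on $(\pr g,k)$ and $X_s$. It also improves the ellipticity bound, because $g-P_1g$ and $\pr_tP_1g$ are $O(\ep)$ in $L^\infty$.

\medskip\noindent\emph{Improvement of the bound on $a$.}
By Theorem \ref{Str}, Proposition \ref{struct}(b), and the inequality $\langle F\rangle_\nu\le\nu^{3/2}\|F\|$,
\[
\mu^\vs\nu^{-1/2}\big\|\langle\Theta_\mu\rangle_\nu\big\|_{L^2}\les\ep^2\big(\mu^{5/3-s+2\vs}+\nu\mu^{1/2-s+\vs}\big)\les\ep^2\mu^{-2\vs}.
\]
Summing over $\nu\le\mu$ gives $a([0,T])\les T^{1/6}+\ep^2$.

For a smooth solution, the best constants in (B1)--(B3) depend continuously on $T$, and the assumptions hold for small $T$. Lemma \ref{cont} and \eqref{energy} with $\sigma=3$ now extend the solution to $[0,\ep]$. The low frequencies of $(\pr g,k)$ stay bounded in $L^2$, since their time derivative does. Undoing the rescaling proves the Main Theorem.\qed

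\section{Proof of the Trilinear Theorem}\label{s4}

In this section $\lea$ allows a power of $\log2\nu$. Given a unit vector $\om$, let $\pr_\perp=\om\wedge\pr$.

\subsection{Sector symbols}
We call $m(\gamma,\eta)$ a \emph{$\theta$-symbol} at frequency $\nu$ if it is supported where $|\eta|\sim\nu$ and $|\om\wedge\eta|\les\theta\nu$, and stays bounded under repeated application of $\pr_\gamma$, $\nu\,\om\cdot\pr_\eta$ and $\theta\nu\,\pr_\eta$. Its kernel is bounded by $\theta^2\nu^3(1+\theta\nu|z|+\nu|\om\cdot z|)^{-100}$.

Write $u[m]=\Op(m_{<\nu})u^\pm_\nu$. In $L^\infty$ we have $u[m]=O(\|u_\nu\|_\infty)$ and
\begin{equation}\label{rules}
\begin{gathered}
c(\gamma)u[m]=u[cm]+O(\nu^{-1}B^2),\qquad\pr_ju[m]=u[i\eta_jm]+O(B^2),\\
\pr_tu[m]=u[-ip^\pm m]+O(\theta^{-1}B^2)\quad\text{if }m=m(g,\eta).
\end{gathered}
\end{equation}
These follow from Proposition \ref{struct}(a). For the last one, substitute $\pr_tu^\pm_\nu=L^\pm u^\pm_\nu-i\HH^\pm u^\pm_\nu$. Moving the coefficients of $\HH^\pm$ across the kernel costs $\nu(\theta\nu)^{-1/2}B\|u_\nu\|_\infty$.

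Let $h$ have frequency $\sim\nu$, and let $|J|\gtrsim1/\nu$. Since $\|\pr_th\|_\infty\les\nu\|h\|_\infty+\|Lh\|_\infty$, averaging over subintervals of length $\sim1/\nu$ gives
\begin{equation}\label{sup}
\sup_J\|h\|_\infty\les\nu^{1/2}\|h\|_{L^2_JL^\infty}+\|Lh\|_{L^1_JL^\infty},\qquad\sup_J\|u_\nu\|_\infty\les a(J)^{1/2}.
\end{equation}

\subsection{Bent angular projections}
In the next two lemmas $\nu^{-1/2}\le\theta\le1$ and $d=\theta^2\nu$. The interval $J$ satisfies $|J|\sim1/d$ and $a(J)\le\theta^2$. Let $v=(\pr_\xi p)_{<\nu}(x,\om)$ and $L_\om=\pr_t+v\cdot\pr$.

\begin{lemma}[Approximate optical function]\label{opt}
There is a real function $\alpha$ on $J\times\R^3$ such that, with $\mathsf r=L_\om(\om\cdot x+\alpha)$,
\begin{gather*}
|\pr\alpha|\lea\min(\theta,d^{-1/2}B),\qquad|\pr^2\alpha|\lea\nu^{1/2}B,\\
\theta^{-1}|\pr_\perp\mathsf r|+|\pr\mathsf r|\lea\nu^{1/2}B+\theta^{-1}B^2 .
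\end{gather*}
\end{lemma}

\begin{proof}
We have $v\cdot\om=p_{<\nu}(x,\om)$. Let $\mu$ be large, with $d\le\mu\le\kappa\nu$. By Proposition \ref{struct}(c),
\[
P_\mu p(\cdot,\om)=\sum_\pm u[\vv^\pm]+O(\mu^{-1}B^2),\qquad \vv^\pm=O(|\hat\eta\mp\om|^2).
\]
The function $\Omega_\om=\pr_\xi p(\om)\cdot\eta-p^\pm(\eta)$ has size $\mu|\hat\eta\mp\om|^2$. Let $\chi_{\theta'}$ be a dyadic partition of unity in $|\hat\eta\mp\om|$, and set
\[
\alpha=\operatorname{Re}\sum_{\mu,\pm}\ \sum_{\theta'\ge\theta}u[\,i\chi_{\theta'}\vv^\pm/\Omega_\om].
\]
Each symbol is $\mu^{-1}$ times a $\theta'$-symbol that depends only on $g$ and $\eta$. The bounds on $\pr\alpha$ and $\pr^2\alpha$ follow from Bernstein's inequality, \eqref{sup}, and $\|u_\mu\|_\infty\les\mu^{-1/2}B$.

Next, $\pr_j\mathsf r=\pr_jp_{<\nu}+L_\om\pr_j\alpha+\pr_jv\cdot\pr\alpha$. The last term is $\lea\theta\nu^{1/2}B$. So is the contribution of the frequencies $\mu\les d$ to the first term.

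We compute $L_\om\pr_j\alpha$ by \eqref{rules}. The terms in which $\pr_j$ falls on a coefficient are $O(B^2)$. The main terms cancel the part of $\pr_jP_\mu p$ with angles at least $\theta$. The remaining angles contribute $O(\theta^2\mu^{1/2}B)$, and the errors are $O(B^2/\theta')$. For $\pr_\perp$, the factor $\om\wedge\eta$ improves these two bounds to $O(\theta^3\mu^{1/2}B)$ and $O(B^2)$.
\end{proof}

\begin{lemma}\label{bent}
Let $K(\eta)$ be a $\theta$-symbol. Let $h$ have spectrum in a ball of radius $O(\kappa\nu)$ about a point $\rho\om$ with $\rho\sim\nu$. There is a function $\tilde h$, with spectrum in the doubled ball, such that $\|\tilde h\|_\infty\les\|h\|_\infty$ and
\begin{gather}
\sum_{j\le2}(\theta\nu)^{-j}\|\pr_\perp^j(\tilde h-K(D)h)\|_\infty\lea d^{-1}\nu^{1/2}B\|h\|_\infty,\label{b1}\\
\|L\tilde h\|_{L^1_JL^\infty}\lea\|Lh\|_{L^1_JL^\infty}+a(J)^{1/2}\nu^{1/2}\|h\|_{L^2_JL^\infty}.\label{b2}
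\end{gather}
\end{lemma}

\begin{proof}
Let $\check K$ be the kernel of $K$. For $F$ of frequency $\les\nu$, define
\[
\widetilde KF(x)=\int\check K(x-x')F(y)\,dx',\qquad y=x'+(\alpha(x)-\alpha(x'))\om .
\]
We claim that for $j\le2$,
\begin{equation}\label{b3}
\|\pr_\perp^j(\widetilde K-K)F\|_\infty+\|(\widetilde K-K)\pr_\perp^jF\|_\infty\lea(\theta\nu)^j\theta^{-2}\nu^{-1/2}B\|F\|_\infty .
\end{equation}
For $j=0$ this holds because $|F(y)-F(x')|\les\nu|x-x'|\,\|\pr\alpha\|_\infty\|F\|_\infty$. For $j=1,2$, differentiate under the integral in the first term, and integrate by parts in $x'$ in the second. Each derivative on $\check K$ costs $\theta\nu$. Relative to $\|F\|_\infty$, the other terms have size $\nu|\pr\alpha|$ if $j=1$, and $\theta\nu^2|\pr\alpha|+\nu^2|\pr\alpha|^2+\nu|\pr^2\alpha|$ if $j=2$. Lemma \ref{opt} now gives \eqref{b3}.

Write $\delta v=v(x)-v(x')$. The chain rule gives
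\[
[L_\om,\widetilde K]F=\int\check K(x-x')\,Y\cdot\pr F(y)\,dx',
\]
where
\[
Y=\big(\delta v-(\delta v\cdot\om)\om\big)+\big(v(x')-v(y)\big)+\big(\mathsf r(x)-\mathsf r(x')-\delta v\cdot\pr\alpha(x')\big)\om .
\]
The following bounds hold up to weights that are absorbed by $\check K$:
\begin{gather*}
|\delta v|\les(\theta\nu)^{-1/2}B,\qquad|y-x'|\lea\nu^{-1},\\
\nu|\mathsf r(x)-\mathsf r(x')|\les\theta^{-1}\|\pr_\perp\mathsf r\|_\infty+\|\pr\mathsf r\|_\infty .
\end{gather*}
They control the second and third parts of $Y$. The first part is orthogonal to $\om$, so we integrate it by parts as above. This costs $\theta\nu|\delta v|+|\pr v|+\nu|\delta v||\pr\alpha|\lea\nu^{1/2}B$. Thus
\begin{equation}\label{b4}
\|[L_\om,\widetilde K]F\|_\infty\lea(\nu^{1/2}B+\theta^{-1}B^2)\|F\|_\infty .
\end{equation}

Let $\tilde h=\tP_\nu\widetilde Kh$, where $\tP_\nu$ is supported in the doubled ball and equals $1$ on the original one. Then \eqref{b1} follows from \eqref{b3}.

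The symbol $p(\eta)-\pr_\xi p(\om)\cdot\eta$ vanishes to second order on $\R_+\om$. Hence, on the doubled ball,
\[
L-L_\om\equiv\nu^{-1}\Op(q_{<\nu})\pr_\perp^2\equiv\nu^{-1}\pr_\perp^2\Op(q_{<\nu})
\]
for a smooth $q(\gamma,\eta/\nu)$. Here $\equiv$ means equality modulo operators of norm $\lea\nu^{1/2}B$ on $L^\infty$. By \eqref{b3}, we may replace $\widetilde K$ by $K$ in the commutator with this operator. Moreover $[\nu^{-1}\pr_\perp^2K,\Op(q_{<\nu})]$ has norm $O(d(\theta\nu)^{-1/2}B)$, so it is $\equiv0$. The commutators with $\tP_\nu$ are also $\equiv0$. Together with \eqref{b4}, this gives
\[
\|L\tilde h\|_\infty\lea\|Lh\|_\infty+(\nu^{1/2}B+\theta^{-1}B^2)\|h\|_\infty .
\]
Now integrate over $J$, using $\theta^{-1}a(J)\le a(J)^{1/2}$ and \eqref{sup}.
\end{proof}

\subsection{Decomposition of the null form}
By conjugation we may take $\iota_0=+$. By a partition of unity and \eqref{mult}, we may assume that $h,w,w'$ have spectra in balls of radii $\sim\kappa\nu,\kappa\la,\kappa\la$. Either $\vartheta\gtrsim1$ on these balls, or $\vartheta=O(\kappa)$ on fixed enlargements of them. In the first case there is a single piece, with $\theta=1$. In the second we decompose $\NN=\sum_\theta\NN_\theta$ dyadically according to $\vartheta\sim\theta$. The last piece contains all $\vartheta\les\nu^{-1/2}$.

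Let $d=\theta^2\nu$. For $\om\in\theta\mathbb Z^3$ near the unit sphere, let $q_\om=q((\iota_1\hat D-\om)/\theta)$ and $q'_\om=q'((\iota_2\hat D-\om)/\theta)$ be sector cutoffs. We take $q'=1$ on a large ball. Cut into sectors and separate variables. Except for the last piece, $\nul_\theta/(i\Omega)$ is then a rapidly convergent sum of symbols
\[
c(g)\sum_\om K_\om(\eta)q_\om(\xi),
\]
where $K_\om$ is a $\theta$-symbol about $\om/|\om|$. Multipliers $\tP_\la$ have been absorbed into $w$. If $\iota_1\ne\iota_2$, then $K_\om$ carries an additional factor $\nu/\la$. It suffices to treat one such symbol. Put
\begin{gather*}
\Psi^0_\om=c_{<\nu}K_\om(D)h,\qquad w^0_\om=q_\om w,\qquad w'^0_\om=q'_\om w',\\
\Phi=\sum_\om\int\Psi^0_\om w^0_\om\overline{w'^0_\om}\,dx.
\end{gather*}
The symbol $\nul_\theta/d$ has a similar expansion, for the last piece as well. By orthogonality of the sectors and \eqref{mor},
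\begin{equation}\label{triv}
|\Phi|+d^{-1}|\NN_\theta|\les\Phi_* .
\end{equation}
This disposes of the last piece, for which $d\sim1$.

Introduce the form
\[
\mathcal O(\Psi,f,f')=i\int\big(\HH^{\iota_2}(\Psi f)-\Psi\HH^{\iota_1}f-(\HH\Psi)f\big)\overline{f'}\,dx .
\]
At frequencies $\nu,\la,\la$ it differs from the form with symbol $i\Omega$ by at most $C\nu^{1/2}B\|\Psi\|_\infty\|f\|\|f'\|$, provided $\iota_1=\iota_2$. Indeed $\pp-p=O(\la^{1/2}B)$, and commuting with $\Psi$ gains a factor $\nu/\la$. If $\iota_1\ne\iota_2$, this error and the ones below are larger by $\la/\nu$. That is compensated by the extra factor in $K_\om$.

In $\NN_\theta$ we may truncate the coefficients at frequency $\theta\nu$, at the cost $d(\theta\nu)^{-1/2}B\|h\|_\infty$. We may then insert $q'_\om$ and restore the coefficients. It follows that
\begin{equation}\label{NO}
\NN_\theta=\sum_\om\mathcal O(\Psi^0_\om,w^0_\om,w'^0_\om)+O(\nu^{1/2}B\|h\|_\infty).
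\end{equation}

We need a bound for $\mathcal O$ that tolerates tails outside the sectors. Let $P'$ be a cutoff that equals $1$ on the spectral ball of $w$ and is supported in its double. Let $\mathsf Z$ be $\iota_1\hat D$, cut off outside a wide annulus $|\xi|\sim\la$. Set
\begin{align*}
\|f\|_\om&=\|f\|+\theta^{-1}\|(\mathsf Z-\om)f\|+\theta^{-1}\|(1-P')f\|,\\
[\Psi]_\om&=\sum_{j\le2}(\theta\nu)^{-j}\|\pr_\perp^j\Psi\|_\infty ,
\end{align*}
and define $\|f'\|_\om$ in the same way from $w'$. Suppose $\Psi$ has spectrum in the enlarged ball of $h$. If $\iota_1\ne\iota_2$, suppose also that $f,f'$ have frequency $\sim\la$. Then
\begin{equation}\label{Ob}
|\mathcal O(\Psi,f,f')|\les\big(d\,[\Psi]_\om+\nu^{1/2}B\|\Psi\|_\infty\big)\|f\|_\om\|f'\|_\om .
\end{equation}

To prove this, note first that $|\mathcal O|\les\nu\|\Psi\|_\infty\|f\|\|f'\|$, by the dyadic kernel bounds for $[\HH,\Psi]$. This suffices if $\theta=1$. It also suffices for the term in which both $f$ and $f'$ lie outside their balls.

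In the remaining terms, all three frequencies lie in the enlarged balls. There $\Omega/\nu$ is a quadratic form in $(\eta_\perp/\nu,\xi_\perp/\la)$ with smooth coefficients. In the monomials $\xi_\perp\xi_\perp$ we replace one factor by $\xi'_\perp-\eta_\perp$. At most one $\pr_\perp$ then falls on each of $f$ and $f'$, and \eqref{Ob} follows.

\subsection{Integration by parts on short intervals}
Let $\chi_J$ be a partition of unity in time, subordinate to intervals $J$ of length $2/d$. We claim that for $J\subset I$,
\begin{multline}\label{short}
\Big|\int(\chi_J\NN_\theta+\chi_J'\Phi)\,dt\Big|\\
\lea\nu^{1/2}\|h\|_{L^2_JL^\infty}\big(a(J)^{1/2}+|w|_J+|w'|_J\big)+\|Lh\|_{L^1_JL^\infty}.
\end{multline}
Observe that
\begin{equation}\label{hold}
d\,\|h\|_{L^1_JL^\infty}\les\theta\nu^{1/2}\|h\|_{L^2_JL^\infty}.
\end{equation}
If $a(J)\ge\theta^2$, then \eqref{short} follows from \eqref{hold} and \eqref{triv}.

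Suppose that $a(J)\le\theta^2$, and fix $t_0\in J$. Let $\Psi_\om=c_{<\nu}\tilde h_\om$, where $\tilde h_\om$ is given by Lemma \ref{bent}. When $\theta=1$ we simply take $\tilde h_\om=K_\om(D)h$. Let
\[
w_\om(t)=S^{\iota_1}(t,t_0)q_\om w(t_0),\qquad w'_\om(t)=S^{\iota_2}(t,t_0)q'_\om w'(t_0).
\]
Then
\begin{equation}\label{ibp}
\frac d{dt}\int\Psi_\om w_\om\overline{w'_\om}=\mathcal O(\Psi_\om,w_\om,w'_\om)+\int(L\Psi_\om)w_\om\overline{w'_\om}.
\end{equation}
If $\iota_1\ne\iota_2$, we apply a further wide cutoff $\tP_\la$ to $w_\om$ and $w'_\om$. Summed over $\om$, this adds to \eqref{ibp} an error $O(\la^{1/2}B\cdot\frac\nu\la\|h\|_\infty)$, which is no larger than the error in \eqref{NO}.

With $S=S^{\iota_1}(t,t_0)$ we have
\begin{gather*}
w^0_\om-w_\om=q_\om\big(w(t)-Sw(t_0)\big)+[q_\om,S]w(t_0),\\
(\mathsf Z-\om)[q_\om,S]=[(\mathsf Z-\om)q_\om,S]-[\mathsf Z,S]q_\om,\\
(1-P')(w^0_\om-w_\om)=[P',S]q_\om w(t_0).
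\end{gather*}
Regard $q_\om$ as a function of $\mathsf Z$. Lemma \ref{comm} and \eqref{mult} then give
\[
\Big(\sum_\om\|w^0_\om-w_\om\|_\om^2\Big)^{1/2}\les\min(1,|w|_J)+\theta^{-1}a(J)^{1/2},\qquad\sum_\om\|w^0_\om\|^2_\om\les1 .
\]
The same bounds hold for $w'$. By \eqref{b1} and Proposition \ref{struct}(a),
\[
d\,[\Psi^0_\om]_\om\les(d+\nu^{1/2}B)\|h\|_\infty,\qquad d\,[\Psi_\om-\Psi^0_\om]_\om\lea\nu^{1/2}B\|h\|_\infty .
\]
By \eqref{Ob}, removing the superscripts $0$ in \eqref{NO} and in $\chi_J'\Phi$ produces an error
\[
\lea\|h\|_\infty\Big(\nu^{1/2}B+d\big(\theta^{-1}a(J)^{1/2}+|w|_J+|w'|_J\big)\Big).
\]
By \eqref{hold}, its integral over $J$ is acceptable. Multiplying \eqref{ibp} by $\chi_J$, integrating, and using \eqref{b2} proves \eqref{short}.

Finally, sum \eqref{short} over $J\subset I$ by Cauchy--Schwarz. Let $\chi=\sum_{J\subset I}\chi_J$. Within $I$, both $1-\chi$ and $\chi'$ are supported in a set of measure $O(1/d)$. By \eqref{triv}, the terms they leave over are $O(d^{1/2}\|\Phi_*\|_{L^2(I)})$. Summing over $\theta$ completes the proof.\qed

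\section{Proof of the Strichartz Theorem}\label{s5}

\subsection{Induction on the length of the interval}
Fix $\delta\ll\vs$ and put $r=1/\nu$. We may take $\la$ large in terms of $\delta$. We may also assume that $P=\tP_\la$ is supported in a small cone about $e_3=(0,0,1)$. Call $\psi_t=P^*\psi'_t$ a \emph{test family} if each $\psi'_t$ is a unit vector of $L^2$, supported in a ball of radius $r$ with arbitrary centre $x(t)$.

Let $\mathfrak S(\Delta)$ be the best constant in
\[
\int_I|(w(t),\psi_t)|^2dt\le\mathfrak S(\Delta)\|w\|^2_{V(I)},
\]
over all test families and all $I$ with $|I|\le\Delta$ and $a(I)\le\la^{-1/3-4\delta}$. Trivially $\mathfrak S(\Delta)\les\Delta$. We shall prove that
\begin{equation}\label{ind}
\mathfrak S(\Delta)\les(\log\la)^2\big(\mathfrak S(\la^{-\delta}\Delta)+\la^{1+C\delta}r^2\big),
\end{equation}
with $C$ absolute. After $O(1/\delta)$ iterations, $\mathfrak S(1)\les\la^{1+C'\delta}r^2$. Since $[0,T]$ splits into $O(\la^{1/3+4\delta})$ admissible intervals, the theorem follows.

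To prove \eqref{ind}, we may assume $\Delta=|I|\ge\la^{1+20\delta}r^2$. Write $a=a(I)$ and set
\[
\theta=(\la\Delta)^{-1/2},\qquad R=\theta\Delta=(\theta\la)^{-1},\qquad\phi=\theta^{1/2}.
\]
Choose dyadic $\nu_*\sim1/\Delta$ and $\nu^*\sim\phi\la$. Since $\Delta\le a$,
\[
\la^{-1/3}\le\theta\le\la^{-10\delta},\qquad a\le\la^{-4\delta}\theta,\qquad r\le R .
\]
On $I$ we replace $B$ by $B+(a/\Delta)^{1/2}$; the integral of its square is still $O(a)$. In this section $\tO$ allows powers of $\log\la$, and \emph{negligible} means $O(\la^{-m})$ for all $m$. Put $\ee(t)=\theta+\la^\delta R^{1/2}B(t)$. Then
\begin{equation}\label{e}
\int_I\ee^2\les\theta^2\Delta,\qquad\int_I\ee\les R .
\end{equation}

We first remove the high frequencies of the metric. Let
\[
\HH^\flat=\HH-\tP_\la\Op\Big(\sum_{\mu>\nu^*}\pp_\mu\Big)\tP_\la,
\]
where $\tP_\la$ is real and equals $1$ on a wide annulus. This operator is self-adjoint. Let $L^\flat$ and $S^\flat$ be the corresponding operator and propagator. By Proposition \ref{struct}(c),
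\[
\HH-\HH^\flat=\sum_{\mu>\nu^*}(\la/\mu)\mathsf M_\mu+O(\phi^{-1}B^2).
\]
Fix $t_0\in I$ and let $w=S^\flat(t,t_0)f$. By \eqref{pot}, $|w|_J\les\phi^{-1}a(J)^{1/2}\|w\|_{V(I)}$ for every $J\subset I$. Since $\phi^{-1}a^{1/2}\ll1$, we get $\|w\|_{V(I)}\le2\|f\|$. Hence $S(t_0,t)S^\flat(t,t_0)$ has bounded quadratic variation in operator norm. Consequently $S$ and $S^\flat$ define equivalent norms $V(I)$.

\subsection{Almost conserved symbols}
For a symbol on $|\xi|\sim\la$, we write $Q=O(A)$ if $|\pr_x^\alpha\pr_\xi^{\alpha'}Q|\les A(\nu^*)^{|\alpha|-|\alpha'|}$ for all $\alpha,\alpha'$. By the Calder\'on--Vaillancourt theorem, $\|\Op(Q)\|\les A$. Moreover $Q\#Q'-QQ'$ is bounded by the product of the bounds for $\pr_\xi Q$ and $\pr_xQ'$.

\begin{lemma}\label{dress}
Let $q=q_0(\xi/\la)$, where $q_0$ and $\phi^{-1}\xi\cdot\pr q_0$ are bounded in $C^\infty$ on an annulus. There is a symbol
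\[
Q[q]=q+\sum_{j=1}^{j_0}Q^j,\qquad Q^j=\sum_{\nu_*\le\mu\le\nu^*}Q^j_\mu,
\]
such that the symbol of $[L^\flat,\Op(Q[q])]$ is $O(A(t))$, with $\int_IA\le\theta$. Moreover
\begin{equation}\label{Qb}
\begin{gathered}
(1,\la\pr_\xi)Q^j_\mu=\tO\big(\la^{-(j-1)\delta}\min(a^{1/2},\mu^{-1/2}B)\big),\\
\pr_{t,x}(1,\la\pr_\xi)Q^j_\mu=\tO(\mu^{1/2}B).
\end{gathered}
\end{equation}
For $j\ge2$ we also have $Q^j=O(\theta)$ and $\pr_xQ^j_\mu=\tO(\phi\mu^{1/2}B)$.
\end{lemma}

\begin{proof}
Let $\pp^\flat=\sum_{\mu\le\nu^*}\pp_\mu$. The symbol of $[L^\flat,\Op(Q)]$ is $\mathcal TQ-\sum_{\mu\le\nu^*}\mathcal F_\mu Q$, where
\begin{align*}
\mathcal TQ&=\pr_tQ+i(\pp^\flat\#Q-\pp^\flat Q),\\
\mathcal F_\mu Q&=i\int e^{ix\cdot\eta}\big(Q(x,\xi+\eta)-Q(x,\xi)\big)\hat\pp_\mu(\eta,\xi)\,d\eta .
\end{align*}
Note that $\mathcal F_\mu Q$ is bounded by $\mu^{1/2}B$ times the bound for $\la\pr_\xi Q$.

\emph{Low frequencies.} Let $q+Q^1_{\nu_*}$ be the transport of $q$, from time $t_0$, by the Hamilton flow of $P_{\le\nu_*}p$. In the variables $(x/\Delta,\xi/\la)$ this flow has bounded derivatives, and it changes $\xi/\la$ by $O(a^{1/2})$. So \eqref{Qb} holds for $Q^1_{\nu_*}$. Expanding $\#$ to first order gives
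\[
\mathcal TQ^1_{\nu_*}-\sum_{\mu\le\nu_*}\mathcal F_\mu q=O(B^2+\theta^2\nu_*^{1/2}B).
\]
The integral of this bound is $O(a+\theta^2a^{1/2})$. We set $Q^j_{\nu_*}=0$ for $j\ge2$.

\emph{The recursion.} For $\mu>\nu_*$, let $\chi$ be a cutoff to $\vartheta\gtrsim\phi$, and define
\[
\mathcal B_\mu Q=\sum_\pm\int e^{ix\cdot\eta}\big(Q(x,\xi+\eta)-Q(x,\xi)\big)\,(\chi\vv^\pm/\Omega)_{<\mu}\,\hat u^\pm_\mu(\eta)\,d\eta .
\]
Put $Q^1_\mu=\mathcal B_\mu q$ and $Q^{j+1}_\mu=\mathcal B_\mu\sum_{\mu'<\mu}Q^j_{\mu'}$.

In each case write $Q(x,\xi+\eta)-Q(x,\xi)=(\mu/\la)\rho$, and decompose dyadically into pieces with $\vartheta\sim\theta'\ge\phi$. On each piece, $(\mu/\la)\vv^\pm/\Omega$ is a $\theta'$-symbol about $\hat\xi$, and $\la\pr_\xi$ costs a factor $1/\theta'$.

If $Q=q$, then $\rho$ has size $\theta'$, by the hypothesis on $\xi\cdot\pr q_0$. If $Q=\sum_{\mu'<\mu}Q^j_{\mu'}$, then $\rho=O(\phi\la^{-j\delta})$ by induction, and $\rho$ is smooth in $\eta$ at the scale $\nu^*\ge\mu$. In both cases $\rho$ has size at most $\theta'$, which pays for one derivative $\la\pr_\xi$.

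By \eqref{sup} and Proposition \ref{struct}(a), $\|u_\mu\|_\infty\les\min(a^{1/2},\mu^{-1/2}B)$ and $\|\pr_{t,x}u_\mu\|_\infty\les\mu^{1/2}B$. When $\pr_{t,x}$ falls on $\rho$, we use $\pr_{t,x}\rho=\tO(\mu^{1/2}B)$ and $\|u_\mu\|_\infty\le\phi$. This proves all the stated bounds on $Q^j$ by induction.

\emph{The errors.} We compute $\mathcal T\mathcal B_\mu Q$ by \eqref{rules}. Its main term multiplies the symbol by $i\Omega$. By Proposition \ref{struct}(c), it therefore equals $\mathcal F_\mu Q$, up to the following errors.
\begin{itemize}
\item The error $B^2/\theta'$ of \eqref{rules}. It is multiplied by $\rho$, so it is $O(B^2)$.
\item Terms in which $\pr_{t,x}$ falls on $\rho$ or on a coefficient, or in which a truncation of the coefficients is changed. These are $\tO(\mu^{1/2}B\|u_\mu\|_\infty)=\tO(B^2)$.
\item The contribution of the remainder in $\pp_\mu$, which is $O(B^2)$.
\item The angles $\vartheta\les\phi$. They contribute $O(\phi^3\mu^{1/2}B)$, whose integral is at most $C\phi^3(\nu^*\Delta a)^{1/2}\les\phi^{3/2}a^{1/2}$.
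\end{itemize}
Two kinds of terms have not been cancelled. The terms $\mathcal F_{\mu'}Q^j_\mu$ with $\mu'\le\mu$ are $\tO(B^2)$. The terms $\mathcal F_\mu Q^{j_0}$ are $O(B)$ once $j_0>1+1/\delta$. Altogether $\int_IA=\tO(\la^{-2\delta}\theta)$.
\end{proof}

\subsection{The corrected direction}
Let $\zeta_0=1$ near the support of the symbol of $P$, and let $\zeta_1=1$ near $\operatorname{supp}\zeta_0$. Both cutoffs are supported where $|\xi|\sim\la$ and $|\hat\xi-e_3|\le1/20$. Let $\underline\xi=(\hat\xi_1,\hat\xi_2)$, which we use as a coordinate for directions near $e_3$. Define
\[
\mathsf C=\phi^{-1}\Op(Q[\phi\zeta_0]),\qquad\VV^i=\operatorname{Re}\Op(\zeta_1Q[\hat\xi_i])\quad(i=1,2),
\]
where $\operatorname{Re}$ denotes the self-adjoint part. Then $\|\VV^i\|\le1/10$, and $\|\mathsf C\|+\int_I\|[L^\flat,\mathsf C]\|\les1$. The corrections in $\mathsf C$ are supported within $o(\la)$ of $\operatorname{supp}\pr\zeta_0$. So $\mathsf C\psi_t$ and $\mathsf C^*\psi_t$ equal $\psi_t$, up to negligible errors.

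Call a function \emph{central} if, up to a negligible error, its spectrum lies within $o(\la)$ of $\operatorname{supp}\zeta_0$. We need three properties of $\VV$.

\medskip\noindent
(V1) \emph{For $|y|\le\la^{\delta/2}/\theta$, the operator $e^{iy\VV^i}$ moves frequencies by $o(\la)$ and positions by at most $\la^\delta R$, up to negligible errors.}

By \eqref{Qb}, the $j$-fold commutators of $\VV^i$ with $D$ and with $x$ have norms $O(\la^{-\delta}\phi(\nu^*)^j)$ and $O(\la^{-1}(\nu^*)^{1-j})$. By Duhamel's formula, those of $e^{iy\VV^i}$ have norms $O(\la^{(1-\delta/2)j})$ and $O((\la^{\delta/2}R)^j)$. This proves (V1). It follows that, on central functions, Lemma \ref{comm} needs commutator bounds only on central functions.

\medskip\noindent
(V2) \emph{On central functions, $[\VV^1,\VV^2]=O(\theta\ee)$.}

Let $q^i=\hat\xi_i$. Up to an error $\tO(\la^{-1}\phi\mu^{1/2}B)$, the commutator $[q^1(D),\Op(\mathcal B_\mu q^2)]$ is obtained by inserting the factor $q^1(\xi+\eta)-q^1(\xi)$ into the integral that defines $\mathcal B_\mu q^2$. The result is symmetric in the indices $1,2$, so it cancels in $[\VV^1,\VV^2]$. The same holds for the adjoints. The commutators of $q^i$ with $Q^1_{\nu_*}$ are $O(\nu_*/\la)=O(\theta^2)$. By Lemma \ref{dress}, all other terms are $\tO(\la^{-1}\phi(\nu^*)^{1/2}B)$. This suffices, because $\phi\la^{-1/2}=\theta R^{1/2}$.

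\medskip\noindent
(V3) \emph{For $\om\in\R^2$ with $|\om|\le1/4$, there are functions $\mathsf n_\om(t,x)\in\R^2$ such that}
\[
\mathsf n_\om(x)-\mathsf n_\om(y)=\tO(B|x-y|^{1/2}),\qquad|\mathsf n_\om-\om|+|\pr_\om(\mathsf n_\om-\om)|\les\phi,
\]
\emph{and, for central $F$,}
\begin{equation}\label{V3}
\|(\underline D-\mathsf n_\om)F\|\les\|(\VV-\om)F\|+\ee\|F\| .
\end{equation}

Let $\Upsilon(x,\underline\xi)$ be the real part of $\sum_{\mu\le1/R}Q^1_\mu(x,\la\hat\xi)$, and put $\mathsf n_\om=\om-\Upsilon(x,\om)$. The first two bounds follow from \eqref{Qb}.

The symbol $Q^1_{\nu_*}$ is homogeneous of degree $0$. The other $Q^1_\mu$ depend on $|\xi|$ only through the ratio $|\eta|/|\xi|$, and smoothly so. This ratio is $O(\theta)$ for $\mu\le1/R$. The terms with $\mu>1/R$ are $\tO(R^{1/2}B)$, those with $j\ge2$ are $O(\theta)$, and taking adjoints costs $\tO(\la^{-1}R^{-1/2}B)$. So on central functions,
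\[
\VV=\underline D+\Op(\Upsilon)+O(\ee).
\]
Now $\Upsilon(x,\underline\xi)-\Upsilon(x,\om)$ is an $O(\phi)$ symbol times $\underline\xi-\om$. Also $\|(\underline D-\om)F\|\les\|(\VV-\om)F\|+\phi\|F\|$. Since $\phi^2=\theta$, \eqref{V3} follows.

\subsection{A moving frame}
Choose a real $\chi\in C_c^\infty(\R)$ with $\sum_j\chi(\cdot-j)^2=1$. For $\om\in\theta\mathbb Z^2$, put
\[
\PP_\om=\chi\Big(\frac{\VV^2-\om_2}\theta\Big)\chi\Big(\frac{\VV^1-\om_1}\theta\Big).
\]
Then $\sum\PP_\om^*\PP_\om=1$, and $\PP_\om=0$ unless $|\om|\le1/4$. For central $F$, Lemmas \ref{comm} and \ref{dress} together with (V2) give
\begin{equation}\label{frame}
\begin{gathered}
\sum_\om\|[L^\flat,\PP_\om]F\|^2\les\theta^{-2}A^2\|F\|^2,\\
\sum_\om\|(\VV-\om)\PP_\om F\|^2+\sup_\om\|(\VV-\om)\PP^*_\om F\|^2\les\ee^2\|F\|^2 .
\end{gathered}
\end{equation}

We claim that
\begin{equation}\label{bern}
\|\PP_\om\psi_t\|=\tO(r\la\,\ee(t)).
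\end{equation}
Let $F=\PP_\om^*\PP_\om\psi_t$, so that $\|\PP_\om\psi_t\|^2\le\|PF\|_{L^2(|x-x(t)|\le r)}$. Let $F'$ be the product of $PF$ with a Schwartz bump of frequency $\les1/R$ that is at least $1$ for $|x-x(t)|\le R$. Put $\mathsf n=\mathsf n_\om(t,x(t))$. By (V3) and \eqref{frame},
\[
\|(|\underline D-\mathsf n|+\theta)F'\|\les\ee\,\|\PP_\om\psi_t\| .
\]
For fixed $\xi_3$ we have $\int(|\underline\xi-\mathsf n|+\theta)^{-2}d\xi_1d\xi_2=\tO(\la^2)$. By Cauchy--Schwarz in $(\xi_1,\xi_2)$, the $L^2$ norm of $F'$ on each vertical line is $\tO(\la\ee)\|\PP_\om\psi_t\|$. Integrating over a disc of radius $r$ proves \eqref{bern}.

Let $b_\om=\pr_\xi p(\gamma,\xi)$, evaluated at the direction with $\underline\xi=\mathsf n_\om$. A \emph{tube} $\tau$ of direction $\om$ is a solution of $\dot x_\tau=b_\om(t,x_\tau)$ with $x_\tau(t_0)\in R\mathbb Z^3$. We have
\begin{equation}\label{bH}
b_\om(x)-b_\om(y)=\tO(B|x-y|^{1/2}),\qquad\int_IB\les\la^{-2\delta}R^{1/2}.
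\end{equation}
So, for two tubes of the same direction, $|x_\tau-x_{\tau'}|^{1/2}$ varies by $o(R^{1/2})$ over $I$. The same is true of any two integral curves of $b_\om$. The points $x_\tau(t)$ therefore remain $R/2$-separated and $2R$-dense.

By normalizing bumps centred at these points, we obtain functions $\chi_\tau(t,x)$ at scale $R$. For each $\om$ they satisfy $\sum_\tau\chi_\tau^2=1$ and $(\pr_t+b_\om\cdot\pr)\chi_\tau=O(\ee/R)$. On central functions,
\[
i[\HH^\flat,\chi_\tau]=\pr\chi_\tau\cdot\Op(\pr_\xi p)+O(\ee/R),
\]
and the error is localized near the tube. Furthermore $\pr_\xi p-b_\om$ is a smooth symbol times $\underline\xi-\mathsf n_\om$. Summing over the tubes of direction $\om$ and using \eqref{V3}, we get
\[
\sum_\tau\|[L^\flat,\chi_\tau]F\|^2\les R^{-2}\big(\|(\VV-\om)F\|^2+\ee^2\|F\|^2\big).
\]

Define $\Xi(t):L^2\to\ell^2L^2$ by $\Xi_\tau=\chi_\tau\PP_\om\mathsf C$. By the last estimate, \eqref{frame} and \eqref{e},
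\begin{equation}\label{Xi}
\|\Xi\|+\int_I\|[L^\flat,\Xi]\|\,dt\les1,\qquad\Xi^*\Xi=\mathsf C^*\mathsf C .
\end{equation}
Hence $\Xi$ and $\Xi^*$ are bounded between the scalar and the $\ell^2$-valued spaces $V(I)$. Also $(w,\psi_t)=(\Xi w,\Xi\psi_t)$, up to a negligible error.

\subsection{Conclusion}
Let $|t-t'|\ge\la^{-\delta}\Delta$. By (V1), only the tubes that pass within $C\la^\delta R$ of $x(t)$ at time $t$ contribute to $\Xi\psi_t$. Suppose that two tubes, of directions $\om$ and $\om'$, both do so at both times $t$ and $t'$. Their difference $z$ satisfies
\[
\dot z=z_0+O((\ep+\phi)|\om-\om'|)+\tO(B|z|^{1/2}),
\]
where $z_0$ is a constant vector with $|z_0|\sim|\om-\om'|$. Put $\ell=|\om-\om'||t-t'|$. By \eqref{bH}, $|z|\les\ell+\la^\delta R$ between $t$ and $t'$. Integrating once more gives $\ell\les\la^\delta R$, that is, $|\om-\om'|\les\la^{2\delta}\theta$. Thus only $O(\la^{C\delta})$ tubes contribute at both times. By \eqref{bern},
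\begin{equation}\label{off}
\sum_\tau\|\Xi_\tau(t)\psi_t\|\,\|\Xi_\tau(t')\psi_{t'}\|\les\la^{2+C\delta}r^2\,\ee(t)\ee(t').
\end{equation}

Consider the operator $\mathcal Af(t)=(S^\flat(t,t_0)f,\Xi\psi_t)$ from $\ell^2L^2$ to $L^2(I)$. Divide $I$ into intervals of length about $\la^{-\delta}\Delta$. By \eqref{Xi}, $\|\Xi^*S^\flat f\|_{V(I)}\les\|f\|$. So the diagonal and adjacent blocks of $\mathcal A\mathcal A^*$ have norm $O(\mathfrak S(\la^{-\delta}\Delta))$. On the other blocks, the kernel is bounded by \eqref{off}. By \eqref{e}, these blocks together have norm $O(\la^{1+C\delta}r^2)$. Therefore
\[
\|\mathcal A\|^2\les\mathfrak S(\la^{-\delta}\Delta)+\la^{1+C\delta}r^2 .
\]

It remains to replace the constant $f$ by $f(t)=S^\flat(t_0,t)\Xi w(t)$, where $\|w\|_{V(I)}=1$. We argue as in \cite{KoT,HHK}. Stopping each time $f$ has moved by $2^{-j}$ gives a step function $f_j$, with $O(4^j)$ steps, such that $\|f-f_j\|\le2^{-j}$. The values of $f_{j+1}-f_j$ have bounded square sum. So each such difference contributes $O(\|\mathcal A\|)$ in $L^2(I)$, and so does $f_0$. After $O(\log\la)$ steps the remainder is at most $\la^{-10}$. This proves \eqref{ind}.\qed

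\section{Proof of the reduction steps}\label{s6}

\subsection{The equations}
For a vacuum metric \eqref{metric}, the ADM equations and the coordinate formula for the Ricci tensor give
\begin{align}
\pr_tg_{ij}&=\beta\cdot\pr g_{ij}-2Nk_{ij}+g_{aj}\pr_i\beta^a+g_{ia}\pr_j\beta^a,\label{eqg}\\
\pr_tk_{ij}&=\beta\cdot\pr k_{ij}-\tfrac12Ng^{ab}\pr_a\pr_bg_{ij}-\pr_i\pr_jN+N\mathcal Q_{ij}+c\,\Theta\,\pr n+c\,\pr G.\label{eqk}
\end{align}
Here $\mathcal Q$ is a linear combination of contractions, by $g$, of $\pr g\otimes\pr g$ and $k\otimes k$. Using \eqref{constr}, we also have
\begin{align*}
\pr_t\tr k={}&-\Delta_gN+N|k|^2+\beta\cdot\pr\tr k,\\
\pr_t\Gamma^i={}&g^{ab}\pr_a\pr_b\beta^i+\beta\cdot\pr\Gamma^i-\Gamma\cdot\pr\beta^i+2Nk^{ab}\Gamma^i_{ab}\\
&-2k^{ia}\pr_aN+\tr k\,\nabla^iN-N\nabla^i\tr k .
\end{align*}
So \eqref{gauge} is a linear elliptic system for $(N,\beta)$, of the form
\begin{equation}\label{ell}
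(1-g^{ab}\pr_a\pr_b)n=\pr_tG^0+c\,\Theta\Theta+c\,\pr G .
\end{equation}

\subsection{Proof of Lemma \ref{cont}}
Write $B^\rho=B^\rho_{2,\infty}$. Since $s>3/2$, the usual product and composition estimates hold. At low frequencies we use $\Theta_1\in L^4$ and $\pr\Theta_1\in L^2$. In particular $\|c\,\Theta\Theta\|_{B^{\sigma-2}}\les E_sE_\sigma$.

Under (B1), the operator $\Op((1+(P_1g^{ab})\xi_a\xi_b)^{-1})$ inverts the linear operator in \eqref{ell}, from $B^s$ to $B^{s-2}$, up to an error $O(\ep)$. So that operator is invertible. By elliptic regularity it is also invertible from $H^m$ to $H^{m-2}$. Since $G=G^0-\int_0^tn$, we have $\|\pr G\|_{B^{\sigma-2}}\les e_\sigma+T\sup_t\|n\|_{B^\sigma}$. Then \eqref{ell} gives $\|n\|_{B^\sigma}\les E'_\sigma$.

To construct the gauge near a time $t_0$, take the development of the data at $t_0$ given by Theorem \ref{classical}. We look for embeddings $\Phi_t(x)=(t,x)+\varphi_t(x)$, with $\varphi_t\in H^m$ and $\varphi_{t_0}=0$. Up to signs, $G=\mathcal G(\Phi)$ consists of the components of the tension field of $\Phi$ in the frame formed by the unit normal and the $\pr_i\Phi$. It is thus a second order quasilinear elliptic operator in $\Phi$. The components of $\pr_t\Phi$ in the same frame are $(N,\beta)=\mathcal E(\Phi,\pr\Phi)\pr_t\Phi$. Condition \eqref{gauge} reads
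\[
(\mathcal G'(\Phi)+\mathcal E)\,\pr_t\Phi=\pr_tG^0+(1,0).
\]
The operator on the left, from $H^m$ to $H^{m-2}$, depends smoothly on $\varphi\in H^m$. At $t_0$ it is the one we just inverted. So this is an ordinary differential equation in $H^m$, and it has a local solution. The time integral of \eqref{gauge} shows that $\mathcal G(\Phi)\in H^{m-1}$, so $\varphi\in H^{m+1}$. Iterating, $\Phi$ is smooth.

Finally, if $E_3<\infty$, then $\Theta$ and $\pr G$ are bounded. For $\sigma>3$, \eqref{ell} and \eqref{gauge} bound $\|n\|_{B^{\sigma+1}}$ and $\|\pr G\|_{B^{\sigma-1}}$ by $C(1+E_\sigma)$, where $C$ may depend on the smooth data. The classical energy estimate for \eqref{eqg}--\eqref{eqk} then bounds all norms up to time $T$. We restart the construction there.\qed

\subsection{Proof of Proposition \ref{struct}(a)--(c)}
All the bounds in (a), except the one for $Lu_\nu$, follow from the definition of $B$, Bernstein's inequality and \eqref{mor}. For the time derivatives we use $\pr_tg=c\,\Theta$ and $\pr_tk=\pr(c\,\Theta)+c\,\Theta\Theta$.

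Let $m_\nu(t)=1+\nu(1+t\nu)^{-3/2}$. From $G=G^0-\int_0^tn$ and Lemma \ref{cont} we get
\begin{equation}\label{layer}
\|P_\nu(c\,\pr G)\|+\|P_\nu\pr_tG^0\|+\|n_\nu\|\les\nu^{1-\sigma}m_\nu(t)E'_\sigma .
\end{equation}
The product with $c$ is handled by a paraproduct decomposition, using $m_\mu\les m_\nu\max(\mu/\nu,(\nu/\mu)^{1/2})$. Note that $m_\nu\les\nu^{1/6}B^2$, and that $\|m_\nu\|_{L^q}\les\nu^{1-1/q}$ for $1\le q\le\infty$.

Call $F$ a \emph{quadratic error} at frequency $\nu$ if
\[
\|F\|_\infty\les\ep\nu^{-\vs}B^2,\qquad\nu^{-1}\|F\|_{L^\infty L^2}+\nu^{-1/2}\|F\|_{L^2L^2}\les\nu^{-\sigma}E'_\sigma .
\]
The following are quadratic errors.
\begin{itemize}
\item The functions in \eqref{layer}, divided by $\nu$.
\item The expressions $\nu^{-1}P_\nu(c\,\Theta\Theta)$ and $P_\nu(c\,\Theta)-c_{<\nu}\Theta_\nu$.
\item The result of applying $\Op(q_{<\nu})\Op(q'_{<\nu})-\Op((qq')_{<\nu})$ or $\Op(q_{<\nu})^*-\Op(\bar q_{<\nu})$ to $\Theta_\nu$, for smooth symbols $q,q'$ of order zero.
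\end{itemize}
For the first item use Bernstein's inequality. For the others, the $L^\infty$ bounds follow from \eqref{mor} and the coefficient bounds in (a). For the $L^2$ bounds, some factor $\Theta$ or $c$ has frequency $\gtrsim\nu$. We put that factor in $L^2$ and bound the rest by (a).

Let $U=(g,k)$ and $\ell(g,\xi)U=\Pi(g-2i|\xi|_g^{-1}k)$, so that $u=T_\ell U$. The principal part of \eqref{eqg}--\eqref{eqk} is $\pr_tU=\mathcal A_0(\gamma,D)U+\mathcal A_1(g,D)n$, where
\[
\mathcal A_0=\begin{pmatrix}i\beta\cdot\xi&-2N\\ \frac12N|\xi|_g^2&i\beta\cdot\xi\end{pmatrix}.
\]
The range of $\mathcal A_1$ consists of symmetrized tensor products with $\xi$. Hence
\begin{equation}\label{diag}
\ell\mathcal A_0=-ip\,\ell,\qquad\ell\mathcal A_1=0 .
\end{equation}
It follows that $Lu_\nu$ is a quadratic error. This completes (a).

By the definition of $G$, \eqref{constr} and \eqref{ell}, each of
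\[
\pr\big(g^{ab}\pr_ag_{bj}-\tfrac12g^{ab}\pr_jg_{ab}\big),\quad g^{ij}g^{ab}\pr_a\pr_bg_{ij},\quad\pr(g^{ab}k_{ab}),\quad g^{ab}\pr_ak_{bj},\quad g^{ab}\pr_a\pr_bn
\]
is a sum of terms $c\,\Theta\Theta$, $c\,\pr G$, $\pr_tG^0$ and $n$. The kernel of the symbol of this system consists exactly of the pairs of TT tensors, with $n=0$. Inverting the symbol on the complement of its kernel shows that $\nu r_\nu$ is a quadratic error. This is (b).

Taylor's formula and the H\"older bound in (a) give
\[
P_\nu c(\gamma)=(c')_{<\nu}\gamma_\nu+O(\ep\nu^{-1-\vs}B^2).
\]
We apply this to $p$ and substitute (b). If $h$ is transverse to $\eta$, then
\begin{equation}\label{dp}
\pr_gp(\xi)h=-\frac N{2|\xi|_g}h^{ij}\xi_i\xi_j=O(|\xi|\,|\hat\xi\wedge\hat\eta|^2|h|).
\end{equation}
This proves (c) for $p$. The Fourier transform $\hat\pp(\eta,\xi)$ is the average of $\hat p(\eta,\xi)$ and $\hat p(\eta,\xi+\eta)$, each multiplied by a smooth cutoff that equals $1$ for $|\eta|\ll\kappa\la$. So (c) holds for $\pp$ as well.\qed

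\subsection{Proof of Proposition \ref{struct}(d)}
Call a term \emph{cubic} if its $L^2$ norm is $O(\ep B^2\la^{-\sigma}E_\sigma)$. By (B2), cubic terms may be put into $R$.

\medskip\noindent\emph{Step 1: the quadratic part.}
In $Lu_\la=(\pr_t+i\HH)P_\la T_\ell U$, substitute \eqref{eqg} and \eqref{eqk} for the time derivatives. The term $c\,\pr G$ goes into $R$, by \eqref{layer}. Call the rest $\mathcal W(\gamma,k)$.

Write $c\,\pr\Theta=\pr(c\,\Theta)+c\,\Theta\Theta$. Then $\mathcal W(x)$ is a sum of $O(1)$ iterated integrals with Schwartz kernels at scale $1/\la$. Each integrand contains coefficients $c(\gamma(y))$. It also contains either one factor $\Theta$, or two such factors and a factor $\la^{-1}$.

If every $\Theta$ in a term has frequency $\ll\la$, then some coefficient has frequency $\sim\la$. We rewrite that coefficient as $\la^{-1}\tP_\la(c\,\Theta)$. A term with two factors $\Theta$ of low frequency and a coefficient of high frequency is cubic, by (a). We may therefore assume that each term contains a factor $\Theta_{\rm hi}$ of frequency $\gtrsim\la$. This factor satisfies $\|\Theta_{\rm hi}\|\les\la^{1-\sigma}E_\sigma$.

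Now expand every coefficient about $\gamma(x)$. We expand to first order in the terms with one factor $\Theta$, and to order zero in those with two. With $\delta\gamma=\gamma(y)-\gamma(x)$, the remainders are averages of
\[
|\delta\gamma|^2|\Theta_{\rm hi}|\qquad\text{and}\qquad\la^{-1}|\delta\gamma|\,|\Theta|\,|\Theta_{\rm hi}| .
\]
Both are cubic, by (a) and Cauchy--Schwarz.

Everything discarded is of third order in $(\gamma-\gamma(x),k)$. So what remains is the second order Taylor polynomial of $\mathcal W$ at the constant state $(\gamma(x),0)$. Its linear part vanishes, by \eqref{diag}. Since $\delta\gamma$ is an integral of $\pr\gamma$, its quadratic part is a bilinear operator in $(\Theta,\Theta)$. The symbol of this operator is $\la^{-1}$ times a bounded smooth function of $(\gamma(x),\xi_1/\la,\xi_2/\la)$. It is supported where $|\xi_1+\xi_2|\sim\la$.

\medskip\noindent\emph{Step 2: substitution of half waves.}
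Decompose the two inputs into frequencies $\nu\le\mu$, so that $\mu\gtrsim\la$. The terms with $\nu$ bounded are cubic. In the others we substitute (b).

Suppose first that $\mu\sim\la$. The remainder $r_\nu$ gives a cubic term. The remainder $r_\mu$ gives a term of size $\ep\nu^{1/2-\vs}B\|r_\mu\|$, which is acceptable in $L^1L^2$. Suppose next that $\mu\gg\la$, so that $\nu\sim\mu$. By \eqref{mor}, either remainder gives a term of size $\ep\la^{-1/2}B\mu\|r_\mu\|$, which is acceptable after summing over $\mu$.

We may also move coefficients from one input or output point to another, change their truncation, and insert a cutoff $\tP_\la$ on the output. Each of these operations gains a factor $\min(\nu,\la)^{-1/2}B$, and so produces a cubic error.

We arrive at terms of the shape stated in (d). Their symbols have size $\nu$ if $\mu\sim\la$, and size $\mu^2/\la$ if $\mu\gg\la$. It remains to check that they are null.

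\medskip\noindent\emph{Step 3: the null structure.}
Freeze $\gamma$ and take two TT plane waves $h_1,h_2$, with frequencies $\xi_1,\xi_2$ and with $n=0$. Let $\xi_3=\xi_1+\xi_2$. The quadratic part of $\mathcal W$ has three contributions.
\begin{itemize}
\item[(i)] The linear operator $\pr_t+ip(D)$ acts on the quadratic part of $P_\la T_\ell U$. This gives $\Omega$ times a smooth symbol.
\item[(ii)] The linear variation of $\HH$ acts on the linear part of $u_\la$. This contains a factor \eqref{dp}.
\item[(iii)] The operator $P_\la\ell(\xi_3)$ acts on the quadratic part of $N(\mathcal Q-\frac12g^{ab}\pr_a\pr_bg)$.
\end{itemize}
Each contribution is $N$ times a function of $g$ and the frequencies. Only (iii) occurs when $\mu\gg\la$, and its symbol is then $\mu^2/\la$ times a smooth function of $(\xi_3/\la,\xi_1/\mu)$. Contributions (i) and (ii) vanish to second order where $\vartheta=0$.

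For (iii), pair the output with a tensor $h_3$ that is TT with respect to $\xi_3$. Up to scalar symbols, we obtain complete contractions of $h_1,h_2,h_3$ with frequency vectors. Each frequency vector contracted with some $h_j$ gives a factor $O(\vartheta)$. The number of such vectors is even, because the $h_j$ have six indices in all. If there are none, the only nonzero contraction is $\tr(h_1h_2h_3)$.

Let $e$ be the $g$-unit vector along $\xi_3$, and let $h_j'$ be the restriction of $h_j$ to $e^\perp$. Then $h_je=O(\vartheta)$, and $\tr h_j'=-h_j(e,e)=O(\vartheta^2)$. The product of three traceless symmetric $2\times2$ matrices has trace zero. Therefore
\[
\tr(h_1h_2h_3)=\tr(h_1'h_2'h_3')+h_3(h_1e,h_2e)=O(\vartheta^2).
\]
Thus the total symbol vanishes to second order where $\vartheta=0$. After division by the size found in Step 2 it is bounded in $C^\infty$, so it is $O(\vartheta^2)$ uniformly. This proves (d).\qed

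\begin{thebibliography}{99}
\bibitem{AIT} A. Ai, M. Ifrim, D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, arXiv:2110.15296.
\bibitem{AM} L. Andersson, V. Moncrief, \emph{Elliptic-hyperbolic systems and the Einstein equations}, Ann. Henri Poincar\'e 4 (2003).
\bibitem{BC} H. Bahouri, J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\bibitem{CB} Y. Choquet-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952).
\bibitem{EL} B. Ettinger, H. Lindblad, \emph{A sharp counterexample to local existence of low regularity solutions to Einstein's equations in wave coordinates}, arXiv:1603.05167.
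\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HKM} T. Hughes, T. Kato, J. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977).
\bibitem{KR} S. Klainerman, I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. 161 (2005).
\bibitem{KRS} S. Klainerman, I. Rodnianski, J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015); arXiv:1204.1767.
\bibitem{KRT} S. Klainerman, I. Rodnianski, T. Tao, \emph{A physical space approach to wave equation bilinear estimates}, arXiv:math/0106091.
\bibitem{KT} S. Klainerman, D. Tataru, \emph{On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$}, J. Amer. Math. Soc. 12 (1999).
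\bibitem{KoT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{MR} G. Moschidis, I. Rodnianski, \emph{On well-posedness for the timelike minimal surface equation}, arXiv:2504.01244.
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{ST0} H. Smith, D. Tataru, \emph{Sharp counterexamples for Strichartz estimates for low regularity metrics}, Math. Res. Lett. 9 (2002).
\bibitem{ST} H. Smith, D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).
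\bibitem{W} Q. Wang, \emph{Rough solutions of Einstein vacuum equations in CMCSH gauge}, arXiv:1201.0049.
\bibitem{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\end{thebibliography}
\end{document}
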